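\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\C}{{\mathbb C}}
\nc{\KK}{{\mathbb K}}
\nc{\bK}{{\mathbf K}}
\nc{\pa}{\partial}
\nc{\al}{\alpha}
\nc{\la}{\lambda}
\nc{\om}{\omega}
\nc{\on}{\operatorname}
\nc{\ad}{\on{ad}}
\nc{\Res}{\on{Res}}
\nc{\Der}{\on{Der}}
\nc{\Fh}{{\widehat F}}
\nc{\Kh}{{\widehat K}}
\nc{\gh}{{\widehat\gamma}}
\nc{\g}{{\mathfrak g}}
\nc{\h}{{\mathfrak h}}
\nc{\m}{{\mathfrak m}}
\nc{\z}{{\mathfrak z}}
\nc{\ab}{{\mathfrak a}}
\nc{\pp}{{\mathfrak p}}
\nc{\s}{{\mathfrak s}}
\nc{\hw}{{\widetilde{\mathfrak h}}}
\nc{\zw}{{\widetilde{\mathfrak z}}}
\nc{\GG}{{\mathfrak G}}
\nc{\PP}{{\mathfrak P}}
\nc{\Ss}{{\mathfrak S}}
\nc{\VV}{{\mathfrak V}}
\nc{\A}{{\mathcal A}}
\nc{\Z}{{\mathcal Z}}
\nc{\K}{{\mathcal K}}
\nc{\Oo}{{\mathcal O}}
\nc{\N}{{\mathcal N}}
\nc{\R}{{\mathcal R}}
\nc{\V}{{\mathcal V}}
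\nc{\Ll}{{\mathcal L}}

\begin{document}

\title{Commuting Flows, Loop Algebras and Algebraic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Lax pairs from commuting flows. Consider an infinite hierarchy of
evolution systems in one space variable and any number of unknown functions,
whose leading matrices are invertible and diagonalizable with constant
eigenvalues. From the linearized equations alone we construct a Lie algebra of
nonlocal symmetries that is transitive on the phase space. Modulo a nilpotent
ideal it is a semisimple loop algebra, in which the stabilizer of a point
consists of the sections of a sheaf of Lie algebras on an algebraic curve.

If infinitely many canonical conservation laws are independent, the loop algebra
is nonzero. The hierarchy then has a zero--curvature representation with spectral
parameter on the curve, and it maps dominantly to a generalized
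Drinfeld--Sokolov hierarchy. If it is also irreducible, this map has
finite--dimensional fibers, and the rational functions on the curve are recursion
operators. This is a converse to the description of soliton hierarchies by
Ben-Zvi and Frenkel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Background.}

An evolution equation may be called integrable in two senses. The first asks for
a Lax pair, that is, a family of flat connections depending on a spectral
parameter. The second asks only for an infinite family of commuting flows and
conservation laws. A Lax pair is what one needs in order to solve the equation.
The second property has the advantage of being intrinsic.

The passage from the first property to the second is well understood. Drinfeld
and Sokolov \cite{DS} attached a hierarchy to each affine Lie algebra. Ben-Zvi
and Frenkel \cite{BF}, building on \cite{FF}, identified the whole phase space of
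such a hierarchy with a double quotient $LG^X_-\backslash LG/A_+$ of a loop
group. Here $LG^X_-$ consists of the loops that extend to an affine curve, and
the flows come from a Heisenberg subgroup $A\supset A_+$. They allowed an
arbitrary curve and any Heisenberg subgroup with strongly regular elements. It is
natural to ask whether this picture accounts for all soliton hierarchies.

The evidence comes from the symmetry approach to classification, surveyed in
\cite{MSY,HS}. There one fixes the shape of the equation, lists the cases with
higher symmetries, and then looks for a Lax pair or a linearizing substitution
for each entry. This has been done for scalar equations of low order, for
homogeneous polynomial scalar equations of any order \cite{SW}, and for
two--component systems of order two \cite{MSY}. Recently Mikhailov, Novikov and
Wang \cite{MNW} classified the homogeneous polynomial two--component hierarchies
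that begin in order three or five. All the non-triangular S--integrable entries
of their list are related to Drinfeld--Sokolov systems of rank two. For order
four, see \cite{Shi}. In the same spirit, Igonin and Manno \cite{IM} computed the
Lie algebras governing zero--curvature representations of several systems and
found algebras of functions on curves. Habibullin, Khakimova and Smirnov
\cite{HKS} proposed that Lax pairs and recursion operators can always be
extracted from the linearized equation. To our knowledge, no general implication
from commuting flows to a Lax pair has been published.

\subsection{The Present Work.}

We prove such an implication for any number of components and any order, without
homogeneity, a Hamiltonian structure or a recursion operator. By a {\em
hierarchy} we mean an infinite sequence of commuting evolution systems of
increasing orders, whose leading matrices are invertible and diagonalizable with
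constant eigenvalues (Definition~\ref{hierarchy}). The eigenvalues may be
repeated, as they are for vector and matrix equations. As in \cite{HS}, a
hierarchy is {\em S--integrable} if it has infinitely many independent canonical
conservation laws. Theorems \ref{main} and \ref{irreducible} may be summarized as
follows.

\medskip

{\em Every S--integrable hierarchy has a Lax representation in a nonzero
semisimple Lie algebra, with spectral parameter on an algebraic curve. Its phase
space maps to the associated double quotient of a loop algebra, compatibly with
the flows, and the differential of this map is surjective. If the hierarchy is
irreducible, the differential has finite--dimensional kernel, and the function
field of the curve consists of recursion operators.}

\medskip

The class of spectral data is somewhat wider than in \cite{BF}. The curve may be
singular and may have several points at infinity, and the sheaf of Lie algebras
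may be twisted and may degenerate at finitely many points. For repeated
eigenvalues the Heisenberg subalgebra is replaced by a subalgebra that need not
be abelian.

The proof has three steps.
\begin{enumerate}
\item[(1)] The linearized equations have formal Baker--Akhiezer solutions, which
we read as a generating series $\Psi(z)$ of vector fields. The commutator
$[\Psi(z_1),\Psi(z_2)]$ is supported where two waves resonate. The higher flows
force it to have constant structure coefficients, so that the fields close into a
Lie algebra.
\item[(2)] A wave resonates with only finitely many others. We deduce that this
Lie algebra, modulo its center, embeds in a finite--dimensional Lie algebra over
a field of Laurent series.
\item[(3)] The stabilizer of a point is a lattice. The associative algebra it
generates has a discrete center, which gives the coordinate ring of the curve.
\end{enumerate}
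For KdV the only resonance is $z_1+z_2=0$, and step (1) produces the relation
$[e,f]=h$ of $\mathfrak{sl}_2$, with $h$ the generating series of the flows.

Several ideas are borrowed. Formal symmetries and formal diagonalization come
from \cite{IS,MSY}, and formal exponential solutions of the linearized equation
from \cite{CLL}. The role of resonances is familiar from \cite{ZS} and from the
symbolic method of \cite{SW}. The proof of Lemma~\ref{dong} follows that of
Dong's lemma \cite{Kac}. Section~\ref{curve} imitates the theory of lattices in
Lie groups \cite{Ra} and uses Razmyslov's trace identity for Capelli polynomials
\cite{Ro}. That a lattice in a {\em given} loop algebra comes from a curve is
known; see Abedin \cite{Ab}.

We also state what is not proved. We do not treat leading matrices that are
degenerate or have variable eigenvalues. We describe the map to the double
quotient at the generic point and on the level of Lie algebras. When the loop
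algebra vanishes we show that the transitive Lie algebra is nilpotent, but we do
not construct a linearizing substitution.

\subsection{Summary of Contents.}

In \S\ref{dressing} we define the fields $\Psi(z)$. In \S\ref{locality} we
compute their commutators. In \S\ref{algebra} we form the resulting Lie algebra
and its finite--dimensional model. The curve is constructed in \S\ref{curve}. The
main theorems are stated and proved in \S\ref{systems}.

\subsection{Fields, Topologies, etc.}\label{conventions}

All fields and derivations are over $\C$. Derivations act on series coefficient
by coefficient. The degree of a Laurent series in $z^{-1}$ is its highest
exponent. In several variables, degree means total degree.

We use the linear topology on spaces such as $k((z^{-1}))^n$, with $k$ discrete.
A set is {\em bounded} if it lies in a linearly compact subspace. A statement
holds for {\em small} vectors if it holds on some open subspace. A {\em lattice}
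is a complement to a linearly compact open subspace, so its bounded subspaces are
finite--dimensional. We write $V_E$ for the completed extension of scalars to a
field $E$.

We often use the following form of {\em descent}. If a finite--dimensional
subspace of $E^I$ is stable under a set of derivations of $E$, then it is spanned
by vectors that they kill. A basis in reduced echelon form has this property.

\section{Dressing Fields.}\label{dressing}

In this section we bring the linearized equations to constant coefficients, at
the cost of adjoining nonlocal variables. This produces a distinguished frame of
vector fields on the phase space.

\subsection{Hierarchies.}

Let $F$ be an algebraic closure of the field of rational functions in the
variables $u_i^{(j)}$, where $1\le i\le n$ and $j\ge0$. Let $D$ be the total
derivative, $Du_i^{(j)}=u_i^{(j+1)}$. The K\"ahler differentials $\Omega_F$ form
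a free module with basis $du_i$ over the ring $F[\pa]$ of differential operators,
with $\pa$ acting as the Lie derivative along $D$. Fix integers
$d_1,\dots,d_n$. The column $\theta^0=(\pa^{d_i}du_i)$ is a basis of
$F((\pa^{-1}))\otimes_{F[\pa]}\Omega_F$.

A {\em flow}, or evolution system, is a derivation $D_\tau$ of $F$ commuting with
$D$. Its {\em linearization} is the matrix pseudodifferential operator
$\ell_\tau$ defined by $D_\tau\theta^0=\ell_\tau\theta^0$.

\subsubsection{Definition.}\label{hierarchy}
A {\em hierarchy} is a sequence of commuting flows $D_1,D_2,\dots$ whose
linearizations have orders $2\le m_1<m_2<\cdots$ and have diagonalizable leading
coefficients with eigenvalues in $\C^\times$. It is {\em regular} if the joint
eigenspaces of these leading coefficients are lines. We put $D_0=D$ and
$\ell_0=\pa$.

\medskip

Examples are the KdV, Sawada--Kotera, Krichever--Novikov, nonlinear Schr\"odinger
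and Landau--Lifshitz hierarchies, as well as matrix KdV and vector NLS. The
weights $d_i$ accommodate systems such as the Boussinesq equation. The next lemma
adapts the classical construction of \cite{IS,MSY} to all the flows at once.

\subsubsection{Lemma.}\label{formal}
There is a basis $\theta^1=G\theta^0$, with $G\in GL_n(F[[\pa^{-1}]])$, in which
all the $\ell_\tau$ are block diagonal and the leading coefficient of $\ell_\tau$
on the block $\al$ is a scalar $\la_{\tau\al}$. In this basis there is a block
diagonal operator $L=\pa+\sum_{j\ge0}L_j\pa^{-j}$ over $F$ such that
$D_\tau(L)=[\ell_\tau,L]$ for all $\tau$.

\subsubsection{Proof.}
In any basis, commutativity of the flows gives
\begin{equation}\label{flat}
D_\tau(\ell_\sigma)-D_\sigma(\ell_\tau)=[\ell_\tau,\ell_\sigma].
\end{equation}
So the leading coefficients commute, and we diagonalize them over $F$. Suppose
that the leading coefficient of $\ell_\tau$ is not scalar. Successive changes of
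basis $1+T\pa^{-j}$ make $\ell_\tau$ block diagonal according to its eigenspaces.
An off--diagonal block $P$ of another $\ell_\sigma$ then satisfies
$D_\tau(P)=\ell'_\tau P-P\ell''_\tau$, where $\ell_\tau'$ and $\ell_\tau''$ have
different scalar leading terms. Hence $P=0$. Repeating this within each block, we
obtain $\theta^1$.

Now work in one block and put $L_{(\sigma)}=(\ell_\sigma/\la_\sigma)^{1/m_\sigma}$.
The derivation $D_\tau-\ad\ell_\tau$ sends $\ell_\sigma$ to an operator of order
at most $m_\tau$, by \eqref{flat}. It therefore sends $L_{(\sigma)}$ to one of
order at most $m_\tau-m_\sigma+1$. Let $\Ll_N$ be the complex affine space of
operators $L=\pa+\cdots$ such that $D_\tau(L)-[\ell_\tau,L]$ has order at most
$-N$ for all $\tau\le N$. We have shown that $\Ll_N$ is not empty.

Let $v\pa^j$ be the leading term of a difference of two elements of $\Ll_N$, and
write $\ell_1=\la_1\pa^{m_1}+b\pa^{m_1-1}+\cdots$. If $N\geq 1$ and $j+m_1-1>-N$,
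then $m_1\la_1Dv+[b,v]=0$. This equation has a finite--dimensional space of
solutions. So the truncations of the $\Ll_N$ at any fixed order are eventually
finite--dimensional, and they stabilize. The stable truncations form a surjective
projective system, and any element of its limit will do.

\subsection{The Covering.}

Expand $\pa=L+\sum_{j\ge0}U_jL^{-j}$ and $\ell_\tau=\sum_jV_{\tau j}L^j$, with
coefficients that are block diagonal matrices over $F$. Put
$U(z)=\sum U_jz^{-j}$ and $V_\tau(z)=\sum V_{\tau j}z^j$.

\subsubsection{Definition.}
The {\em canonical densities} $\rho_{\al j}$ are the traces of the blocks of the
$U_j$. The hierarchy is {\em S--integrable} if, for some choice of $L$, their
variational derivatives span an infinite--dimensional complex vector space.

\medskip

For blocks of size one and $j\ge1$, these are the usual densities $\on{res}L^j$
of \cite{MSY,HS}, up to nonzero factors and total derivatives. The condition
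excludes linear equations and the Burgers equation.

\subsubsection{}
Let $W(z)=\sum_{j\ge0}W_jz^{-j}$ be a block diagonal matrix with indeterminate
entries. Let $\Fh$ be an algebraic closure of the field they generate over $F$,
and let $F_N\subset\Fh$ be the algebraic closure of $F(W_0,\dots,W_N)$. Extend
$D$ by $DW(z)=U(z)W(z)$. Then $D$ preserves each $F_N$. For the operator
$W=\sum W_j\pa^{-j}$, this equation is equivalent to $LW=W\pa$.

The operator $[W^{-1}\ell_\tau W,\pa]=W^{-1}D_\tau(L)W$ has order at most zero.
So the part $\om_\tau(\pa)$ of $W^{-1}\ell_\tau W$ of positive order has
coefficients in the field $C=\ker D\subset\Fh$. It is block diagonal with leading
terms $\la_{\tau\al}\pa^{m_\tau}$, and $\om_0=\pa$. Extend $D_\tau$ to $\Fh$ by
$D_\tau W=\ell_\tau W-W\om_\tau$, that is,
\begin{equation}\label{sato}
D_\tau W(z)=V_\tau(z)W(z)-W(z)\om_\tau(z).
\end{equation}
This is compatible with $LW=W\pa$, so the extension commutes with $D$. We do not
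need the extensions to commute with each other.

A derivation $\zeta$ of $\Fh$ is {\em vertical} if it kills $F$. The map
$\zeta\mapsto R_\zeta=W(z)^{-1}\zeta W(z)$ identifies the vertical derivations
with the block diagonal matrices over $\Fh[[z^{-1}]]$.

\subsection{The Fields.}

The $\Fh[\pa]$--module $\Omega_{\Fh/F}$ is a union of finite--dimensional
submodules. Hence $M=\Fh((\pa^{-1}))\otimes_{\Fh[\pa]}\Omega_\Fh$ has dimension
$n$ over $\Fh((\pa^{-1}))$. Its basis $\theta=W^{-1}\theta^1$ satisfies
$D_\tau\theta=\om_\tau(\pa)\theta$. For $f\in\Fh$ write
$$df=\sum_jX_j(f)\,\pa^j\theta\ \text{ in }M,\qquad \Psi(z)=\sum_jX_jz^j.$$
Thus $\Psi(z)$ is a row of $n$ derivations $\Fh\to\Fh((z^{-1}))$, and
\begin{equation}\label{baker}
\Psi(z)D_\tau f=D_\tau\Psi(z)f+(\Psi(z)f)\,\om_\tau(z).
\end{equation}
Let $k\subset\Fh$ be the kernel of $\Psi(z)$, an algebraically closed field. Put
$$K=k((z^{-1})),\qquad \m=K^n,\qquad
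\delta_af=\Res\,(\Psi(z)f)\,a(z)\quad(a\in\m_\Fh),$$
where $\Res$ is the coefficient of $z^{-1}$. Call a $k$--derivation $c$ of $\Fh$
{\em linear} if there is a block diagonal $R_c\in\mathfrak{gl}_n(K)$ with
$[c,\delta_a]=\delta_{R_ca}$ for all $a\in\m$.

\subsubsection{Lemma.}\label{basic}
\begin{enumerate}
\item[(1)] The field $k$ contains $C$ and all solutions of nonzero linear
differential equations over $C$. It is stable under derivations commuting with
$D$.
\item[(2)] The map $\m_\Fh\to\Der(F,\Fh)$ is onto, and its kernel $\Lambda$ is a
lattice. In particular $R_c$ is determined by $c$.
\item[(3)] A vertical $k$--derivation $\zeta$ is linear if and only if
$W(z)^{-1}\zeta W(z)$ has coefficients in $k$, and then the two meanings of
$R_\zeta$ agree. Such derivations form a linearly compact Lie algebra $\z_+$, and
$\z_{+,\Fh}$ is the space of all vertical $k$--derivations.
\item[(4)] Each $D_\tau|_F$ extends to a linear $k$--derivation $p_\tau$ with
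$\deg(R_{p_\tau}+\om_\tau)\le0$. The $p_\tau$ normalize $\z_+$ and commute modulo
$\z_+$.
\end{enumerate}

\subsubsection{Proof.}
The module $M$ has no torsion, and a derivation commuting with $D$ acts on $M$
compatibly with $d$. This gives (1). The space $\m_\Fh$ is the continuous dual of
$M$, in which $\Fh\otimes\Omega_F=\Fh[\pa]^n$ is a lattice. This gives (2).

Let $\zeta_l$ run through the vertical derivations for which $R_{\zeta_l}$ is a
matrix unit times a power of $z$. They commute with $D$, and
$\zeta_l\theta=-R_{\zeta_l}(\pa)\theta$. For $a$ with complex coefficients we get
$$[\zeta_l,\delta_a]=\delta_{R_{\zeta_l}a},\qquad
[D_\tau,\delta_a]=-\delta_{\om_\tau a}.$$
Any vertical derivation is a sum $\zeta=\sum f_l\zeta_l$. If it kills $k$ and all
$f_l$ lie in $k$, it is therefore linear. Conversely, the matrix $\Psi(z)u$ is
invertible and $\zeta\Psi(z)u=(\Psi(z)u)\sum f_lR_{\zeta_l}$, so linearity forces
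$f_l\in k$. The conditions $\zeta(k)=0$ are linear equations on the $f_l$ with
coefficients in $k$, by (1). This proves (3).

By (2), $D_\tau=\delta_a+\sum f_l\zeta_l$ for some $a$ and $f_l$. So $D_\tau$
agrees with $\sum f_l\zeta_l$ on $k$. This remains true when we replace each
$f_l$ by its image $\bar f_l$ under a $k$--linear retraction $\Fh\to k$. Take
$p_\tau=D_\tau-\sum\bar f_l\zeta_l$. The commutators in (4) are vertical and
linear, so they lie in $\z_+$.

\subsubsection{Lemma.}\label{degree}
For all $N$ and $f\in\Fh$, the series $\Psi(z_1)\cdots\Psi(z_N)f$ has total
degree bounded above.

\subsubsection{Proof.}
Its entries lie in $\mathcal S=\Fh((z_1^{-1}))\cdots((z_N^{-1}))$. Let
$\mathcal S^b$ be the subring of series whose degree is bounded above. Both are
$\Fh((\pa^{-1}))$--modules, with $\pa=D+z_1+\dots+z_N$. We use induction on
$N\ge2$. By the Leibniz rule, $f\mapsto\Psi(z_1)\cdots\Psi(z_N)f$ is a derivation
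modulo $\mathcal S^b$. By \eqref{baker} it factors through $M$, and the image of
$\theta$ is killed by
$$\Delta=D_1+\sum_i\om_1(z_i)-\om_1(D+z_1+\dots+z_N),$$
where each matrix acts on its own index. It suffices to invert $\Delta$ on
$\mathcal S$ and on $\mathcal S^b$, one block at a time.

Write $m=m_1$. Let $\la$ and $\la'$ be the leading coefficients of $\om_1(z_N)$
and of the last term. If $\la\ne\la'$, then $\Delta=(\la-\la')z_N^m(1+E)$, where
$E$ lowers the degree in $z_N$ and does not raise the total degree. If
$\la=\la'$, then
$$\Delta=-m\la z_N^{m-1}(\Delta'+E),\qquad
\Delta'=D+z_1+\dots+z_{N-1}+(\text{a matrix over }C).$$
Since $m\ge2$, the operator $E$ lowers the degree in $z_N$ and raises the total
degree by at most one. The operator $\Delta'$ has an inverse, expanded in
$z_{N-1}^{-1}$, which lowers the total degree by one. In both cases a geometric
series inverts $\Delta$ and preserves $\mathcal S^b$.

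\section{Resonances.}\label{locality}

In this section we compute $\beta=[\Psi(z_1),\Psi(z_2)]$. It has two parts. In
the first, two waves produce a third. In the second, two waves of opposite
frequencies produce a linear derivation.

\subsection{The Support of the Commutator.}

Put $\hbar=z_1^{-1}$, $w=z_2/z_1$ and $v=z_3/z_1$. The rings
$$\R_2=k[w^{\pm1}]((\hbar)),\qquad \R_3=k[w^{\pm1},v^{\pm1}]((\hbar))$$
act on formal series in two and three variables whose degree is bounded above.
By Lemma~\ref{degree}, $\beta$ is a row of $n^2$ derivations with values in
$\N=\Fh[[w^{\pm1}]]((\hbar))$. With
$\om_\tau^{12}=\om_\tau(z_1)\otimes1+1\otimes\om_\tau(z_2)$ we have
\begin{equation}\label{two}
\beta(D_\tau f)=D_\tau\beta(f)+\beta(f)\,\om_\tau^{12}.
\end{equation}
For $e\in\C^\times$, let $\N_e\subset\N$ consist of the series in which each
homogeneous component is killed by a power of $w-e$. The sum of the $\N_e$ is
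direct.

\subsubsection{Lemma.}
We have a finite decomposition $\beta=\sum_e\beta^e$, where $\beta^e$ is a
derivation with values in $\N_e$ that satisfies \eqref{two}.

\subsubsection{Proof.}
Consider the nonzero polynomials
$$1+w,\qquad \la_{1\al}+\la_{1\al'}w^{m_1}-\la_{1\al''}(1+w)^{m_1}.$$
Let $\N'$ be the quotient of $\N$ by the $\N_e$ attached to their nonzero roots.
These polynomials act bijectively on $\N'$. In particular $\pa=D+z_1+z_2$ makes
$\N'$ an $\Fh((\pa^{-1}))$--module, and $\beta$ induces a map from $M$ to $\N'$.
The image of $\theta$ is killed by $D_1+\om_1^{12}-\om_1(\pa)$, whose part of top
degree is invertible on $\N'$. So this map is zero.

\medskip

We write $\beta^0$ for the component with $e=-1$.

\subsubsection{Definition.}\label{local}
Let $e,e'\in k^\times$. A map $\R_2\to K$ is {\em local of type} $(e,e')$ if it
is a composition
$$\R_2\to E=\R_3/(Q,Q')\to K=k((z_3^{-1}))$$
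in which the second map is $K$--linear. Here $Q\in k[[\hbar]][w]$ and
$Q'\in k[[\hbar]][v]$ are monic polynomials, congruent modulo $\hbar$ to powers
of $w-e$ and $v-e'$. We use the same term for matrices of such maps. Note that
$E$ is finite--dimensional over each of the three fields $k((z_i^{-1}))$.

\subsection{Three Waves.}

\subsubsection{Lemma.}\label{fermat}
Consider two curves $\la+\la'w^m=\la''v^m$ with nonzero coefficients and
different degrees. At a point of $(\C^\times)^2$ their intersection multiplicity
is at most two.

\subsubsection{Proof.}
In logarithmic coordinates centered at a common point, the first curve is
$$A_1\frac{\exp(m\eta_1)-1}{m}+A_2\frac{\exp(m\eta_2)-1}{m}=0,\qquad
A_1A_2(A_1+A_2)\ne0.$$
If the second curve is tangent to it, it has the same equation with $m'$ in place
of $m$. The difference of the equations begins with
$\frac12(m-m')(A_1\eta_1^2+A_2\eta_2^2)$, which is nonzero on the tangent vector
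$(A_2,-A_1)$.

\subsubsection{Proposition.}\label{three}
Let $e\ne-1$. There is a local map $B^e:\R_2^{n^2}\to\m$ of type $(e,1+e)$ such
that $\Res_{z_1,z_2}\beta^e\phi=\delta_{B^e(\phi)}$ for all $\phi\in\R_2^{n^2}$.

\subsubsection{Proof.}
The operator $\pa=D+z_1+z_2$ is invertible on $\N_e$, so $\beta^e$ factors
through $M$. Hence
$$\beta^e(f)=\Res_{z_3}(\Psi(z_3)f)\,B,\qquad
B=\sum_{j\in\mathbb Z}\pa^j\beta^e(\theta)\,z_3^{-j-1}.$$
The matrix $B$ has degree bounded above, and \eqref{two} gives
\begin{equation}\label{Bflat}
D_\tau B+B\,\om_\tau^{12}-\om_\tau(z_3)B=0.
\end{equation}
Put $y_1=w-e$ and $y_2=v-1-e$. Each homogeneous component of $B$ is killed by a
power of $y_1$. For $\tau=0$, equation \eqref{Bflat} reads
$(y_2-y_1)B=\hbar DB$, so the same holds for $y_2$. Thus the entries of $B$
generate a module $\V$ over $C[[\hbar,y_1,y_2]]$. Let $\V_0\subset\V$ be the
$C[[\hbar]]$--span of the entries of $B$, $y_1B$ and $y_2B$. We claim that
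$\V=\V_0$.

Write \eqref{Bflat} as $r_\tau B=-\hbar^{m_\tau}D_\tau B$, where $r_\tau$ is a
matrix over $C[[\hbar,y_1,y_2]]$ acting on the entries of $B$. Modulo $\hbar$ it
is diagonal, with entries
$\la_{\tau\al}+\la_{\tau\al'}w^{m_\tau}-\la_{\tau\al''}v^{m_\tau}$. By
Lemma~\ref{fermat}, corresponding entries for $\tau$ and $\tau+1$ generate an
ideal containing $(y_1,y_2)^2$. By successive approximation in $\hbar$, the
module $\V$ is therefore the sum of $\V_0$ and the submodule generated by the
entries of $r_\tau B$ and $r_{\tau+1}B$. The elements of this submodule have
degree at most $\deg B-m_\tau$. Letting $\tau\to\infty$, we see that $\V_0$ is
dense in $\V$. It is also closed, being linearly compact. This proves the claim.

The Cayley--Hamilton theorem now gives polynomials $Q$ and $Q'$ as in
Definition~\ref{local} that kill $B$. Moreover $\V[\hbar^{-1}]$ is
finite--dimensional over $C((\hbar))$ and stable under $D$, and $D$ does not
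raise degrees. So the series $D^jB$, truncated below any fixed degree, span a
finite--dimensional space over $C$. By Lemma~\ref{basic}(1) the coefficients of
$B$ lie in $k$. Take $B^e(\phi)=\Res_{z_1,z_2}B\phi$.

\subsection{Opposite Frequencies.}

For $\phi\in\R_2^{n^2}$ consider the $k$--derivation
$$c(\phi)=\Res_{z_1,z_2}\beta^0\phi.$$

\subsubsection{Proposition.}\label{opposite}
\begin{enumerate}
\item[(1)] For each $N$, the degree of $\beta^0(f)$ is bounded uniformly in
$f\in F_N$.
\item[(2)] There is a matrix $\Sigma$ over $C[[\hbar]]$ with
$(z_1+z_2)\beta^0=\beta^0\Sigma$.
\item[(3)] For small $\phi$ we have $c(\phi)\in\z_+$.
\end{enumerate}

\subsubsection{Proof.}
Put $y=w+1=\hbar(z_1+z_2)$ and $r_\tau=\hbar^{m_\tau}\om_\tau^{12}$. Modulo
$\hbar$, the matrix $r_\tau$ is a diagonal matrix $\bar r_\tau$ with entries
$\la_{\tau\al}+\la_{\tau\al'}(y-1)^{m_\tau}$. Each entry has at most a simple
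zero at $y=0$.

(1) Let $\nu$ be the column of all $\pa^jdu_i$ with $0\le j\le d+d_i$, for a
large $d$. Then $D_1\nu=\ell\nu$ for a matrix differential operator $\ell$ of
order at most $m=m_1$. Let $\ell_{(m)}$ be its coefficient of $\pa^m$. By
\eqref{two},
$$\beta^0(\nu)\bar r_1-y^m\ell_{(m)}\beta^0(\nu)=\hbar\,\Pi'\beta^0(\nu),$$
where the operator $\Pi'$ commutes with $y$ and $\hbar$ and does not raise
degrees. Since $m\ge2$, the left side acts on each column either by an invertible
matrix over $F[[y]]$ or by $y$ times such a matrix. Hence
$y\beta^0(\nu)=\hbar\Pi\beta^0(\nu)$ for an operator $\Pi$ of the same kind. So
$(z_1+z_2)^j\beta^0(\nu)=\Pi^j\beta^0(\nu)$ has degree bounded independently of
$j$, and the same is true of $\beta^0(\pa^j\nu)$. These forms span $\Omega_F$,
and $\Omega_{F_N}$ needs only finitely many more generators.

(2) For $\zeta\in\z_{+,\Fh}$, equation \eqref{sato} gives
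\begin{equation}\label{vertical}
R_{[D_\tau,\zeta]}=D_\tau R_\zeta-[\om_\tau,R_\zeta].
\end{equation}
Let $\mathcal M$ be the $\Fh[[z^{-1}]]$--module spanned by these $R_\zeta$. The
operators \eqref{vertical} preserve $\mathcal M$, and hence each
$z^{-j}\mathcal M$. There is $j_0$ such that the elements of $\mathcal M$ of
degree at most $-j-j_0$ lie in $z^{-j}\mathcal M$. Therefore, if $\zeta$ kills
$F_{N+j_0}$, then $[D_\tau,\zeta]$ kills $F_N$ for every $\tau$. By (1) this
applies to all coefficients of $\beta^0$ of large degree. So the degree of
$\beta^0(f)\om_\tau^{12}=[\beta^0,D_\tau]f$ is at most a constant $b_N$, for all
$f\in F_N$ and all $\tau$.

By successive approximation in $\hbar$, we can write
$y=\hbar\Sigma_\tau+r_\tau T_\tau$ with matrices $\Sigma_\tau$ over $C[[\hbar]]$
and $T_\tau$ over $C[[\hbar,y]]$. Then $\beta^0(y-\hbar\Sigma_\tau)$ has degree
at most $b_N-m_\tau$ on $F_N$. Thus for each $N$ the matrices $\Sigma$ such that
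$\beta^0(y-\hbar\Sigma)$ has degree at most $-N$ on $F_N$ form a nonempty closed
affine subspace. These subspaces decrease, so by linear compactness they have a
common point.

(3) By (2), each $c(\phi)$ equals $c(\phi')$ for some $\phi'\in k((\hbar))^{n^2}$
with $\deg\phi'\le\deg\phi$. By linearity and continuity we may assume that
$\phi\in\hbar^dC[[\hbar]]^{n^2}$. For large $d$ the derivation $c(\phi)$ is
vertical, by (1). Since $[c(\phi),D]=c(\Sigma\phi)$, we have
$DR_{c(\phi)}=-R_{c(\Sigma\phi)}$. By (1), a given coefficient of $R_{c(\phi)}$
ranges over a finite--dimensional $C$--space as $\phi$ varies. This space is
stable under $D$, so it lies in $k$.

\subsubsection{Lemma.}\label{dong}
Every $c(\phi)$ is linear, and $\phi\mapsto R_{c(\phi)}$ is a finite sum of local
maps of types $(-1,e')$.

\subsubsection{Proof.}
By the two propositions, each component of $\beta$ is killed by a polynomial in
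$w$ as in Definition~\ref{local}. Let $Q^0(z_1,z_2)$ be the one for $\beta^0$,
and let $Q(z_1,z_2)$ be the product of all of them. The factors are coprime, so
$\beta^0=\varepsilon\beta$ for some $\varepsilon\in\R_2$.

The triple commutators of the $\Psi(z_i)$, applied to $f\in\Fh$, have degree
bounded above by Lemma~\ref{degree}. By the Jacobi identity,
$[\beta,\Psi(z_3)]f$ is a sum of two terms, killed by $Q(z_1,z_3)$ and by
$Q(z_2,z_3)$ respectively. Hence $\R_3$ acts on $T_f=[\beta^0,\Psi(z_3)]f$
through
$$E=\R_3/\bigl(Q^0(z_1,z_2),\ Q(z_1,z_3)Q(z_2,z_3)\bigr).$$
This algebra is a finite product of quotients of algebras as in
Definition~\ref{local}, of types $(-1,e')$.

Small elements of $\R_2$ span $E$ over $K=k((z_3^{-1}))$. Choose a $K$--basis
$\phi_l$ of $E^{n^2}$ consisting of small elements of $\R_2^{n^2}$, and write
$\phi=\sum\mu_l(\phi)\phi_l$ in $E^{n^2}$. For $a\in\m$,
$$[c(\phi),\delta_a]f=\Res\,T_f\,(\phi\otimes a)
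=\sum_l\,[c(\phi_l),\delta_{\mu_l(\phi)a}]f .$$
Each $c(\phi_l)$ is linear by Proposition~\ref{opposite}(3). So $c(\phi)$ is
linear, with $R_{c(\phi)}=\sum\mu_l(\phi)R_{c(\phi_l)}$.

\section{The Dressing Algebra.}\label{algebra}

In this section we assemble these commutators into a Lie algebra. Evaluating its
elements at points of the spectrum, we obtain a finite--dimensional model.

\subsection{Evaluation.}\label{evaluation}

Let $\KK$ be the field of Puiseux series in $s^{-1}$ over $k$. Put
$\Kh=\prod_\kappa\KK[[\epsilon]]$, where $\kappa$ runs over the elements of $\KK$
of degree one. Map $K$ to $\Kh$ by $a\mapsto(a(\kappa+\epsilon))_\kappa$. By the
Chinese remainder theorem, the $\KK$--span of any open subspace of $K$ is dense
in $\Kh$.

A local map of type $(e,e')$, applied to $a(z_1)b(z_2)$, extends to a continuous
$\KK$--bilinear map $\Kh\times\Kh\to\Kh$. Indeed, fix $\kappa_3$ and $N$, and
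form $E\otimes_K\KK[\epsilon]/(\epsilon^N)$ using $z_3=\kappa_3+\epsilon$. This
algebra is finite--dimensional. In each of its local factors, $z_1$ and $z_2$
equal points $\kappa_1$ and $\kappa_2$ plus nilpotents, and $a(z_1)$ and $b(z_2)$
are given by Taylor's formula. So each Taylor coefficient of the output depends
on finitely many Taylor coefficients of the inputs.

The triples $(\kappa_1,\kappa_2,\kappa_3)$ that occur come from continuous
homomorphisms $E\to\KK$. Hence any one entry determines the triple up to finitely
many choices, and the leading coefficients of the entries are proportional to
$(1,e,e')$.

\subsection{The Bracket.}

Consider the following spaces of linear derivations:
$$\z=\z_++c(\R_2^{n^2}),\qquad \zw=\z+\sum_{\tau\ge0}kp_\tau.$$
Put $\h=\z\oplus\m$ and $\hw=\zw\oplus\m$, and let $x=c+a\in\hw$ act on $\Fh$ by
$\delta_x=c+\delta_a$. With $B=\sum B^e$, define
$$[a,b]=c(a\otimes b)+B(a\otimes b),\qquad [c,a]=R_ca,$$
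and let $[c,c']$ be the commutator of derivations. By \S\ref{locality} we have
$[\delta_x,\delta_y]=\delta_{[x,y]}$.

\subsubsection{Proposition.}
The space $\hw$ is a Lie algebra. The subspaces $\h$ and $\h'=\m+[\m,\m]$ are
ideals, and $\h=\h'+\z_+$.

\subsubsection{Proof.}
Since $R_{[c,c']}=[R_c,R_{c'}]$, it is enough to check the Jacobi identity for a
fixed $x\in\hw$ and for $a,b\in\m$. Its left side is a pair consisting of a
derivation $c'$ and a vector $a'\in\m$, with $c'+\delta_{a'}=0$.

If $a$ and $b$ are small, then $a'$ is small and $c'$ is vertical. The only term
of $c'$ for which this needs comment is $[x,c(a\otimes b)]$ with $x=c(\phi)$. For
$\phi$ of bounded degree over $C$, the values $c(\phi)u_i$ span a
finite--dimensional space, and $[c(\phi),D]=c(\Sigma\phi)$. Hence $x(F)$ lies in
the field generated by $k$ and some $F_N$, which $c(a\otimes b)$ kills for small
$a$ and $b$.

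Thus for small $a$ and $b$ the vector $a'$ is a small element of the lattice
$\Lambda$, and so it is zero. By \S\ref{evaluation}, $a'$ extends to a continuous
bilinear function on $\Kh^n$. So it vanishes for all $a$ and $b$, and then $c'=0$
too. In particular
\begin{equation}\label{jacobi}
[x,c(a\otimes b)]=c(R_xa\otimes b)+c(a\otimes R_xb),\qquad x\in\zw.
\end{equation}
By Proposition~\ref{opposite}(2), every $c(\phi)$ is a finite sum of elements
$c(a\otimes b)$. The remaining assertions follow from this, from \eqref{jacobi}
and from Lemma~\ref{basic}(4).

\subsection{A Finite--Dimensional Model.}

For $x=c+a$ put $\|x\|=\max(\deg R_c,\deg a)$.

\subsubsection{Proposition.}\label{model}
There are a finite extension $K_0$ of $k((s^{-1}))$, a finite--dimensional Lie
algebra $\GG$ over $K_0$ and a homomorphism $\varphi:\hw\to\GG$ with the
following properties.
\begin{enumerate}
\item[(1)] The space $\GG$ is the direct sum of the spans $\GG^0$ and $\GG^+$ of
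$\varphi(\zw)$ and $\varphi(\m)$.
\item[(2)] The element $\varphi(c+a)$ depends only on $(R_c,a)$. Its degree, in a
fixed basis, differs from $\|c+a\|$ by a bounded amount. This remains true after
extending $k$.
\item[(3)] The eigenvalues of $P=\ad\varphi(p_0)$ have degree at most $0$ on
$\GG^0$ and degree $1$ on $\GG^+$. The algebra $\z_+$ preserves a linearly
compact open subspace of $\GG$.
\end{enumerate}

\subsubsection{Proof.}
Let $\PP_0\subset\mathfrak{gl}_n(\Kh)$ be the closed $\KK$--span of the $R_c$ with
$c\in\zw$, and let $\PP=\PP_0\oplus\Kh^n$. By \S\ref{evaluation}, $\PP$ is a Lie
algebra, and for each open subspace $O$ there is an open subspace $O'$ with
$[\PP,O']\subset O$. Write $\Kh^n=\prod\g_\kappa$, where
$\g_\kappa=\KK[[\epsilon]]^n$. The dense subalgebra
$\PP'=\PP_0\oplus\bigoplus\g_\kappa$ is graded by the additive group of $k$. The
weight of $\PP_0$ is zero, and that of $\g_\kappa$ is the leading coefficient of
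$\kappa$.

Call $\mu$ a neighbor of $\kappa$ if $[\g_\mu,\g_\kappa]\ne0$. Each point has
finitely many neighbors. So $\ad\g_\mu$ kills all but finitely many weight
spaces. It also shifts weights by a nonzero amount. Hence
$(\ad\g_\mu)^{n_\mu}=0$ for some $n_\mu$.

Let $\mu_1,\dots,\mu_r$ be the neighbors of $\kappa$. The subspace
$\epsilon^N\g_\kappa$ is preserved by $\PP_0$ and killed by all other $\g_\mu$.
By the Poincar\'e--Birkhoff--Witt theorem, the ideal it generates in $\PP'$ is
$$\sum_{0\le j_i<n_{\mu_i}}
(\ad\g_{\mu_1})^{j_1}\cdots(\ad\g_{\mu_r})^{j_r}\,\epsilon^N\g_\kappa .$$
Let $O\subset\PP$ be the kernel of evaluation at $\kappa=s$, $\epsilon=0$. The
words above have bounded length, so this ideal lies in $O$ for large $N$. For all
but finitely many $\kappa$ we may take $N=0$, because $\g_\kappa$ and the
$\g_{\mu_i}$ lie in $O\cap O'$.

Let $J\subset O$ be the closure of the sum of these ideals. It contains an open
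subspace of $\Kh^n$. Let $J_0$ consist of the elements of $\PP_0$ that vanish to
high order on a large finite set of points. Then $J_0\subset O$ and
$[J_0,\Kh^n]\subset J$. So $J+J_0$ is an open ideal of $\PP$, contained in $O$
and compatible with the decomposition $\PP_0\oplus\Kh^n$.

The coordinates of the map $\hw\to\PP/(J+J_0)$ are linear combinations of
finitely many Taylor coefficients of $R_c$ and $a$. Conversely, $R_c(s)$ and
$a(s)$ are linear combinations of these coordinates. This gives (2), and shows
that the quotient has a form $\GG$ over some $K_0$ that contains the image of
$\hw$. Property (1) holds by density. Property (3) holds because
$R_{p_0}+z$ and all $R_\zeta$ with $\zeta\in\z_+$ have degree at most zero.

\subsubsection{}\label{levi}
Let $\GG'$ be the span of $\varphi(\h')$. This ideal lies in $[\GG,\GG]$, since
$\m=[p_0,\m]$. So its radical is nilpotent. Let $\Ss$ be the quotient of $\GG'$
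by its radical. All derivations of $\Ss$ are inner, so the action of $\GG$ on
$\Ss$ gives a surjection $\GG\to\Ss$. We obtain a homomorphism
$$\psi:\hw\to\Ss .$$
The kernel of $\varphi$ commutes with $\m$, and hence with $\h'$. Therefore
{\em $\h'\cap\ker\psi$ is nilpotent}.

\section{The Curve.}\label{curve}

In this section we show that the stabilizer of the generic point determines an
algebraic curve, and that $\psi(\hw)$ is a loop algebra at its points at
infinity.

\subsection{The Stabilizer.}

Let $\h_d$ be the sum of $\z_+$ and of all $c(\phi)+a$ with $\deg\phi\le d$ and
$\deg a\le d$. By Proposition~\ref{opposite}, the $\h_d$ are linearly compact and
commensurable with each other. We declare them open in $\h$. The action extends
to $\h_\Fh$, and
$$[\delta_x,\delta_y]=\delta_{[x,y]+\delta_x(y)-\delta_y(x)}.$$
Hence the {\em stabilizer} $\Gamma=\{x\in\h_\Fh:\delta_x=0\}$ is a Lie
subalgebra. It is preserved by the operators
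$$\nabla_h=\delta_h+\ad h,\qquad h\in\hw.$$
By Lemma~\ref{basic}, the sum of $\z_{+,\Fh}$ and a compact open complement of
$\Lambda$ maps bijectively onto $\Der_k\Fh$. So $\Gamma$ is a lattice in
$\h_\Fh$.

Put $\bK=(K_0)_\Fh$, so that $\GG_\Fh=\GG\otimes_{K_0}\bK$. The next lemma plays
the role of Borel's density theorem.

\subsubsection{Lemma.}\label{density}
Let $\mathfrak T$ be $\GG_\Fh$ or $\Ss_\Fh$. Let $E$ be a finite product of
Laurent series fields over $\Fh$. Suppose that $E$ acts continuously on
$\mathfrak T$ by $\bK$--linear operators commuting with $P$, and that
$\mathfrak T$ is a finite $E$--module. Then any $E$--submodule that contains the
image of $\Gamma$ contains the image of $\m$.

\subsubsection{Proof.}
On the span of the image of $\m$, the operator $P^{-1}$ is topologically
nilpotent. So the Cayley--Hamilton theorem gives an identity
$1=\sum_{i\ge1}e_iP^i$ there, with topologically nilpotent $e_i\in E$. Since
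$\Gamma$ is a lattice, the image of $\m$ in the quotient by the submodule is
bounded. It generates a finite module over the ring of integers of $E$. As $\m$
is stable under $\ad p_0$, the identity and Nakayama's lemma show that this
module is zero.

\subsubsection{Lemma.}\label{bounded}
Let $f$ be a noncommutative polynomial in operators $\ad x$ with $x\in\Gamma$,
and let $y\in\Gamma$. If the sequence $\varphi(f^jy)$ is bounded, then the $f^jy$
span a finite--dimensional space over $\Fh$.

\subsubsection{Proof.}
For each $x\in\h_\Fh$ there is a constant $d_x$ such that $y\in\h_{d,\Fh}$
implies $[x,y]\in\h_{d',\Fh}$, where $d'=\max(d,\|y\|+d_x)$. Indeed $\ad\z_+$
preserves $\h_d$, and by \eqref{jacobi} the bracket of $y=c+a$ with an element of
$\h'$ is expressed through $R_c$ and $a$. By Proposition~\ref{model}(2), the
numbers $\|f^jy\|$ are bounded above. By induction on $j$, all $f^jy$ lie in one
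$\h_{d,\Fh}$. This space meets $\Gamma$ in a finite--dimensional subspace.

\subsection{The Center.}

The $\bK$--span of $\varphi(\Gamma)$ is a subalgebra, and it contains
$\varphi(\m)$ by Lemma~\ref{density}. For $b\in\m$ it is stable under $\nabla_b$
and $\ad b$, and hence under $\delta_b$. By descent it equals $\GG_1\otimes\bK$
for a subalgebra $\GG_1\supset\GG'$.

Let $\VV_1,\dots,\VV_r$ be the composition factors of the adjoint module of
$\GG_1$. We enlarge $K_0$ so that they are absolutely irreducible. The simple
factors of $\Ss$ are among them. Let
$$\A\subset\prod_j\on{End}_\bK(\VV_j\otimes\bK)$$
be the unital $\Fh$--algebra generated by $\Gamma$. By Burnside's theorem each
projection $\A_j=\A/\pp_j$ spans its matrix algebra. So the ideals $\pp_j$ are
prime, and the center $\Z$ of $\A$ lies in $\bK^r$. Let $\Z_j\subset\bK$ be its
projections.

\subsubsection{Remark.}\label{compact}
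If $\GG'$ acts by zero on $\VV_j$, then $\A_j$ is bounded. This follows from
$\h=\h'+\z_+$ and Proposition~\ref{model}(3).

\subsubsection{Proposition.}\label{center}
No nonzero element of $\Z$ has all its components of negative degree. We have
$\Z=\Fh\otimes_k\Z_0$, where $\Z_0\subset K_0^r$ is a finitely generated
$k$--algebra of dimension at most one.

\subsubsection{Proof.}
Represent such an element by a polynomial $f$ in $\ad\Gamma$. All eigenvalues of
$f$ on $\GG_1\otimes\bK$ have negative degree, so $\varphi(f^jy)\to0$ for
$y\in\Gamma$. By Lemma~\ref{bounded} this sequence lies in a finite--dimensional
$\Fh$--space, so it is eventually zero. Thus $f$ is nilpotent on
$\GG_1\otimes\bK$, and our element is zero.

It follows that the elements of $\Z$ of degree at most $d$ form a
finite--dimensional space. For $b\in\m$, the commutator with $\nabla_b$ preserves
$\A$ and acts on $\Z$ as $\delta_b$. By descent $\Z=\Fh\otimes\Z_0$.

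Choose $g\in\Z_0$ with a pole in each factor where $\Z_0$ is unbounded. The image
of $\Z_0$ in the product of those factors is a discrete $k[g]$--submodule of a
finite--dimensional space over $k((g^{-1}))$, so it is finitely generated. The
kernel is finite--dimensional. Hence $\Z_0$ is finite over $k[g]$.

\subsubsection{Proposition.}\label{finite}
The algebra $\A$ is a finite $\Z$--module. Suppose that $\A_i$ is
infinite--dimensional, and let $K_i$ be the fraction field of $\Z_i$. Then:
\begin{enumerate}
\item[(1)] $K_i\A_i$ is a $K_i$--form of $\on{End}_\bK(\VV_i\otimes\bK)$.
\item[(2)] $\pp_i$ is minimal among the $\pp_j$.
\item[(3)] Some nonzero ideal of $\Z_i$ lifts to elements of $\Z$ that vanish in
every factor $j$ with $\pp_j\not\supset\pp_i$.
\end{enumerate}

\subsubsection{Proof.}
First let $\pp_i$ be minimal among the $\pp_j$, and put $q=\dim\VV_i$. Let
$T\subset\bK$ be the $\Fh$--algebra generated by the traces of elements of
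$\A_i$. Choose a basis of the matrix algebra in $\A_i$. Then $\A_i$ lies in the
$T$--span of the dual basis for the trace form. So $\on{Frac}(T)\A_i$ is a form
of the matrix algebra.

Consider the Capelli polynomial
$$\mathsf c(x;y)=\sum_\pi\on{sgn}(\pi)\,
y_0x_{\pi(1)}y_1\cdots x_{\pi(q^2)}y_{q^2}.$$
It does not vanish on $q\times q$ matrices, so its values on $\A_i$ span a
nonzero ideal $J$. It is alternating in the $q^2$ variables $x_l$, so
$$\sum_l\mathsf c(x_1,\dots,ax_l,\dots,x_{q^2};y)=q\on{tr}(a)\,\mathsf c(x;y).$$
Thus $TJ\subset J$. For any nonzero ideal $I\subset\A_i$, the $T$--module
$JI\subset I$ spans the simple algebra $\on{Frac}(T)\A_i$. Hence $I\supset tT$
for some nonzero $t\in T$.

Apply this to the intersection of the other minimal $\pp_j$. That ideal maps
isomorphically onto a nonzero ideal of $\A_i$, and its elements with central
image are central. We get $tT\subset\Z_i\subset T$, together with (1) and (3).
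Since $\Z$ is Noetherian, $T$ and $\A_i$ are finite over $\Z$. Since $\Z$ has
dimension at most one, every proper quotient of $\A_i$ is finite--dimensional.
This proves (2), and the finiteness of all $\A_j$ and of $\A$.

\subsection{The Loop Algebra.}\label{loop}

Let $\gh=\psi(\Gamma)\subset\Ss_\Fh$. The algebra $\Z_0$ acts on each simple
factor of $\Ss$ by scalars. Let $\Oo$ be its image in $\on{End}\Ss$, and let
$Y=\on{Spec}\Oo$. Let $\K$ be the product of the completed function fields of $Y$
at its places at infinity. If $\Ss=0$, then $Y$ is empty.

\subsubsection{Proposition.}\label{global}
The scheme $Y$ is a reduced affine curve over $k$. The algebra $L\g=\psi(\hw)$ is
a Lie algebra over $\K$ with absolutely simple factors, and $L\g=\psi(\h')$. The
subalgebra $\gh$ is a finite $\Oo_\Fh$--module, and
$\gh\otimes_{\Oo_\Fh}\K_\Fh=L\g_\Fh$.

\subsubsection{Proof.}
The algebra $\A$ preserves $\gh$, and $\ad$ embeds $\gh$ in the image of $\A$ in
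$\on{End}\Ss_\Fh$. So $\gh$ is a finite $\Oo_\Fh$--module.

Let $\s_i=\VV_i$ be a simple factor of $\Ss$. The image of $\m$ in $\s_i$ is
nonzero and stable under $P$, so it is unbounded. Since $\Gamma$ is a lattice,
its image $\gh_i$ is unbounded too. So $\A_i$ is infinite--dimensional and $\Z_i$
is unbounded. Thus $K_i$ is the function field of a component of $Y_\Fh$, and the
embedding $K_i\subset\bK$ defines a place at infinity. By
Proposition~\ref{finite}(1), $K_i\gh_i$ is a $K_i$--form of $\s_i\otimes\bK$.
Factors with the same $\pp_i$ give the same form. By parts (2) and (3), factors
with different $\pp_i$ belong to different components. So the generic fiber of
$\gh$ on each component is absolutely simple.

Next we show that every place $\eta$ at infinity of $K_i$ comes from a factor of
$\Ss$. It comes from some $\VV_j$ with $\pp_j=\pp_i$. Otherwise the Riemann--Roch
theorem would give an element of the ideal in Proposition~\ref{finite}(3), with a
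pole only at $\eta$, all of whose components have negative degree. This would
contradict Proposition~\ref{center}. By Proposition~\ref{finite}(1), the image of
$\GG_1\otimes\bK$ in $\on{End}_\bK(\VV_j\otimes\bK)$ is the simple algebra
obtained from $K_i\gh_i$ by extending scalars along $K_i\cong K_j\subset\bK$. The
ideal $\GG'$ acts nontrivially on $\VV_j$, by Remark~\ref{compact}. So this
simple algebra is a factor of $\Ss_\Fh$, and it defines the place $\eta$.

By weak approximation, $\K$ is therefore the closure of the ring of fractions of
$\Oo$ in $\on{End}\Ss$, and the $\K_\Fh$--span of $\gh$ is $\gh\otimes\K_\Fh$.
This span is a subalgebra in which $\gh$ is a lattice. It contains $\psi(\m)$ by
Lemma~\ref{density}. So it is stable under $\delta_b$ for $b\in\m$, and by
descent it equals $\mathfrak l_\Fh$ for a semisimple $\K$--subalgebra
$\mathfrak l\subset\Ss$. For $h\in\hw$, both $\nabla_h$ and $\delta_h$ preserve
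$\mathfrak l_\Fh$. So $\ad\psi(h)$ is a $\K$--linear derivation of $\mathfrak l$,
and it is inner. Since $\mathfrak l$ spans $\Ss$, we conclude that
$\psi(h)\in\mathfrak l$.

Decompose $\mathfrak l=\mathfrak l^0\oplus\mathfrak l^+$ according to whether the
eigenvalues of $P$ are regular or have a pole. Then
$\psi(\zw)\subset\mathfrak l^0$ and $\psi(\m)\subset\mathfrak l^+$. The second
inclusion is one of finite--dimensional spaces over $k((P^{-1}))$. Its cokernel
is linearly compact, because $\psi(\h_\Fh)$ contains the lattice $\gh$. Hence
$\psi(\m)=\mathfrak l^+$. Finally, $\mathfrak l^++[\mathfrak l^+,\mathfrak l^+]$
is an ideal that meets every simple factor. So $\psi(\h')=\mathfrak l$.

\section{Integrable Systems.}\label{systems}

In this section we translate Proposition~\ref{global} into statements about the
original hierarchy.

\subsection{Spectral Data.}

Let $Y=\on{Spec}\Oo$ be a reduced affine complex curve, with $\K$ as in
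\S\ref{loop}. Let $L\g$ be a Lie algebra over $\K$ with absolutely simple
factors, that is, a product of possibly twisted loop algebras.

\subsubsection{Definition.}
A {\em spectral datum} over a field $E$ is a Lie subalgebra
$\gamma\subset L\g_E$ that is a finite $\Oo_E$--module and satisfies
$\gamma\otimes_{\Oo_E}\K_E=L\g_E$.

\medskip

Thus $\gamma$ is a generically semisimple sheaf of Lie algebras on $Y_E$,
trivialized at infinity. The basic example is the adjoint bundle of a point of
the Grassmannian $LG_-^X\backslash LG$ of \cite{BF}. The tangent space at that
point is $L\g_E/\gamma$.

Let $\ab_+\subset L\g$ be a linearly compact subalgebra. Elements of $L\g$ that
normalize $\ab_+$ and commute modulo $\ab_+$ define commuting flows on the {\em
double quotient}, whose tangent space is $L\g_E/(\gamma+\ab_{+,E})$. In the basic
example, with these elements in a Heisenberg subalgebra and one of them strongly
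regular, the flows form the generalized Drinfeld--Sokolov hierarchy of
\cite[\S8]{BF}.

\subsubsection{The constants.}\label{constants}
So far we have worked over $k$. By Lemma~\ref{basic}(2), the $u_i^{(j)}$ are
algebraically independent over $k$. By Lemma~\ref{basic}(3), the algebraic
closure $F'$ of $k(u_i^{(j)})$ is the field of invariants of $\z_+$. The
derivations $p_\tau$ act on $F'$ as the given hierarchy with its constants
extended to $k$.

The hierarchy is defined over a countable algebraically closed subfield
$k_0\subset\C$. The field $k$ is algebraically closed and has the cardinality of
$\C$, so it is isomorphic to $\C$ over $k_0$. Hence $(k,F',p_\tau)$ is isomorphic
to $(\C,F,D_\tau)$. We make this identification in the statements below.

\subsection{The Main Theorem.}

Put $\ab=\psi(\zw)$ and $\ab_+=\psi(\z_+)$.

\subsubsection{Theorem.}\label{main}
To every hierarchy are attached a complex curve $Y$, a loop algebra $L\g$ and a
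surjection $\psi:\hw\to L\g$, with the following properties.
\begin{enumerate}
\item[(1)] The algebra $\h'$ is transitive on the phase space, in the sense that
$\h'_\Fh\to\Der(F,\Fh)$ is onto. It is an extension of $L\g$ by a nilpotent
ideal.
\item[(2)] The algebra $\gh$ is a spectral datum over $\Fh$, preserved by
$\delta_h+\ad\psi(h)$ for all $h\in\hw$. It thus defines a map from the phase
space to the double quotient by $\ab_+$, which carries $D_\tau$ to the flow of
$\psi(p_\tau)$. The differential
$$\Der(F,\Fh)\to L\g_\Fh/(\gh+\ab_{+,\Fh})$$
of this map is surjective.
\item[(3)] We have $\gh=\Fh\otimes_F\gamma$ for a sheaf of Lie algebras $\gamma$
on $Y_F$. The flows $D_\tau$, $\tau\ge0$, lift to commuting $\Oo$--linear
derivations $\nabla_\tau$ of $\gamma$. In a basis of the generic fiber on any
component of $Y$, they form a zero--curvature representation
$$[D_\tau+\mathsf U_\tau,\ D_\sigma+\mathsf U_\sigma]=0.$$
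The entries of $\mathsf U_\tau$ are rational functions on that component, with
coefficients in $F$.
\item[(4)] The subalgebra $\ab_+$ is open in $\ab$. If the hierarchy is regular,
then $\ab$ is a Heisenberg (that is, Cartan) subalgebra of $L\g$ containing all
$\psi(p_\tau)$. The element $\psi(p_0)$ is then strongly regular: at each place,
all roots take values on it with poles of the same order.
\item[(5)] If the hierarchy is S--integrable, then $L\g\ne0$.
\end{enumerate}

\subsubsection{Proof.}
Parts (1) and (2) follow from Lemma~\ref{basic}, \S\ref{levi} and
Proposition~\ref{global}, since $\Der(F,\Fh)=\h_\Fh/(\Gamma+\z_{+,\Fh})$.

(3) For $\zeta\in\z_+$, the map $c+a\mapsto(W(z)R_cW(z)^{-1},W(z)a)$ carries
$\nabla_\zeta$ to the action of $\zeta$ on coefficients. The spaces
$\Gamma\cap\h_{d,\Fh}$ are finite--dimensional and stable under $\nabla_\zeta$.
By descent, their images under this map are spanned by invariants. Since $\psi$
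depends only on $(R_c,a)$, we get $\gh=\Fh\otimes_F\gamma$, where $\gamma$ is the
space of invariants of $\z_+$ in $\gh$. By Lemma~\ref{basic}(4), the operators
$\nabla_\tau=\nabla_{p_\tau}$ preserve $\gamma$ and commute on it.

(4) In the notation of the proof of Proposition~\ref{global}, we have
$\ab=\mathfrak l^0$. This space is spanned by the $\mathfrak l^0$--components of
the brackets $[x,y]$ with $x,y\in\mathfrak l^+=\psi(\m)$. For small $x$ and $y$
these components lie in $\ab_+$, by Proposition~\ref{opposite}(3). The bracket is
$\K$--bilinear, so $\ab_+$ is open.

In the regular case all $R_c$ are diagonal, so $\ab$ is abelian. It contains
$\psi(p_0)$, and $P$ is invertible on $\mathfrak l^+$. Hence $\ab$ is its own
normalizer, and so it is a Cartan subalgebra. The assertion about poles is
Proposition~\ref{model}(3).

(5) Here we return to the notation used before \S\ref{constants}. Suppose that
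$\Ss=0$. Then $\GG'$ is a nilpotent ideal of $\GG_1$, and it acts by zero on all
$\VV_j$. By Remark~\ref{compact} and Propositions \ref{center} and \ref{finite},
the algebra $\A$ is finite--dimensional.

For $a\in\Lambda$, the derivation $\delta_a$ equals some $\zeta\in\z_{+,\Fh}$,
and $a-\zeta\in\Gamma$. Let $\Lambda'\subset\Lambda$ be the subspace of finite
codimension on which $a-\zeta$ maps to zero in $\A$. For $a\in\Lambda'$, the
element $\zeta$ acts nilpotently on $\GG_1\otimes\bK\supset\varphi(\m_\Fh)$. So
$R_\zeta$ is nilpotent, and for each block $\al$
$$\delta_a\log\det W_\al(z)=\on{tr}R_{\zeta,\al}=0.$$
Let $g_{\al j}$, $j\ge1$, be the coefficient of $z^{-j}$ in $\log\det W_\al(z)$.
We have shown that the $dg_{\al j}$ span a finite--dimensional subspace of
$M/(\Fh\otimes\Omega_F)$, which is the dual of $\Lambda$. But
$Dg_{\al j}=\rho_{\al j}$, so in this quotient
$$dg_{\al j}=\pa^{-1}\sum_i\frac{\delta\rho_{\al j}}{\delta u_i}\,du_i
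=\sum_i\sum_{l\ge0}(-D)^l\Bigl(\frac{\delta\rho_{\al j}}{\delta u_i}\Bigr)
\pa^{-l-1}du_i.$$
By the Wronskian criterion, the variational derivatives of the $\rho_{\al j}$
span a finite--dimensional space over $\C$. So the hierarchy is not
S--integrable with respect to the chosen $L$.

\subsection{Irreducible Hierarchies.}

The map in Theorem~\ref{main} can have large fibers. For example, one may take
the product of KdV and a linear equation. The next condition excludes such
composite systems.

\subsubsection{Definition.}
A hierarchy is {\em irreducible} if every nonzero $F[\pa]$--submodule of
$\Omega_F$ that is stable under the flows has rank $n$. Equivalently, the
linearized equations cannot be made block triangular by a change of basis over
the skew field $F(\pa)$ of fractions of $F[\pa]$. For $n=1$ the condition always
holds.

\subsubsection{Theorem.}\label{irreducible}
Suppose that the hierarchy is irreducible and S--integrable.
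\begin{enumerate}
\item[(1)] The differential in Theorem~\ref{main}(2) has finite--dimensional
kernel.
\item[(2)] The curve $Y$ is irreducible. Its function field embeds in the algebra
of $n\times n$ matrices over $F(\pa)$, and the image consists of recursion
operators for all the flows.
\item[(3)] The number $n$ of unknown functions equals the total order of the
poles of the determinant of $\ad\psi(p_0)$ on $L\g/\ab$.
\end{enumerate}

\subsubsection{Proof.}
By Serre duality, the continuous dual of $L\g_\Fh/\gh$ is
$\Fh\otimes_F\gamma^\vee$, where $\gamma^\vee$ is the $\Oo_F$--module dual to
$\gamma$ with values in the dualizing sheaf. The functionals that vanish on
$\ab_+$ form a $\z_+$--stable subspace. By descent it equals
$\Fh\otimes\Omega'$, with $\Omega'\subset\gamma^\vee$ stable under the flows. The
transpose of the differential embeds $\Omega'$ in $\Omega_F$.

The operator $\ad p_0$ preserves the filtration of $\z_+$ by $\deg R_\zeta$. So
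the continuous dual of $\ab_{+,\Fh}$ is a union of finite--dimensional
$\nabla_0$--stable subspaces. Hence $\gamma^\vee/\Omega'$ is a torsion
$F[\pa]$--module, and $\Oo$ acts on
$F(\pa)\otimes\Omega'=F(\pa)\otimes\gamma^\vee$, commuting with the flows.

This action is faithful. Indeed, every nonzero polynomial in $\nabla_0$ acts
surjectively on $\mathfrak l^+_\Fh$, so torsion functionals vanish there. If
$f\gamma^\vee$ is torsion, then $f\mathfrak l^+_\Fh$ lies in the discrete space
$\gh$, and so $f=0$.

Since $\Oo\ne0$ by Theorem~\ref{main}(5), the module $\Omega'$ is nonzero. So it
has rank $n$. Then $\Omega_F/\Omega'$ is a finitely generated torsion module, and
hence is finite--dimensional. This proves (1).

The module $F(\pa)\otimes\Omega_F$ is irreducible under the flows, so by Schur's
lemma the nonzero elements of $\Oo$ act on it invertibly. An endomorphism
$du\mapsto\mathcal R\,du$ commutes with $D_\tau$ exactly when
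$D_\tau(\mathcal R)=[\ell_\tau,\mathcal R]$, with $\ell_\tau$ written in the
basis $du$. This is the defining equation of a recursion operator, which proves
(2).

By (1), the annihilator of $\Omega'$ in $\m_\Fh$ is discrete. It contains
$\m\cap\ker\psi$, which is a vector space over $\C((P^{-1}))$ and must therefore
vanish. So $\mathfrak l^+\cong\m$ has dimension $n$ over $\C((P^{-1}))$. This
dimension is the total order of the poles of $\det(P|_{\mathfrak l^+})$, which
proves (3).

\subsubsection{Remark.}
For the principal Heisenberg subalgebra of a simple Lie algebra of rank $r$, the
determinant in (3) is a multiple of the $r$th power of the spectral parameter.
This gives the $r$ fields of the generalized KdV hierarchy. For the homogeneous
Heisenberg subalgebra of $\mathfrak{sl}_2$ it gives the two fields of the
nonlinear Schr\"odinger equation. In general, parts (1) and (3) say that the Lax
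operator found above has exactly as many free functions as the equation we began
with.

\begin{thebibliography}{MNW}

\bibitem[Ab]{Ab} R. Abedin, Geometrization of solutions of the generalized
classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld
trichotomy, arXiv:2107.10722.

\bibitem[BF]{BF} D. Ben-Zvi and E. Frenkel, Spectral curves, opers and integrable
systems, Publ. Math. IHES 94 (2001) 87--159.

\bibitem[CLL]{CLL} H. H. Chen, Y. C. Lee and C. S. Liu, Integrability of
nonlinear Hamiltonian systems by inverse scattering method, Phys. Scripta 20
(1979) 490--492.

\bibitem[DS]{DS} V. Drinfeld and V. Sokolov, Lie algebras and equations of
Korteweg--de Vries type, J. Soviet Math. 30 (1985) 1975--2036.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, Kac--Moody groups and integrability of
soliton equations, Invent. Math. 120 (1995) 379--408.

\bibitem[HKS]{HKS} I. Habibullin, A. Khakimova and A. Smirnov, Generalized
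invariant manifolds for integrable equations and their applications,
arXiv:2103.16941.

\bibitem[HS]{HS} R. Hern\'andez Heredero and V. Sokolov, The symmetry approach to
integrability: recent advances, arXiv:1904.01953.

\bibitem[IS]{IS} N. Ibragimov and A. Shabat, Infinite Lie--B\"acklund algebras,
Funct. Anal. Appl. 14 (1980) 313--315.

\bibitem[IM]{IM} S. Igonin and G. Manno, On Lie algebras responsible for
zero-curvature representations of multicomponent $(1+1)$-dimensional evolution
PDEs, arXiv:1703.07217.

\bibitem[Kac]{Kac} V. Kac, Vertex Algebras for Beginners, second edition,
American Mathematical Society, 1998.

\bibitem[MNW]{MNW} A. Mikhailov, V. Novikov and J. P. Wang, Global results on the
classification of two-component integrable evolutionary systems,
arXiv:2606.25802.

\bibitem[MSY]{MSY} A. Mikhailov, A. Shabat and R. Yamilov, The symmetry approach
to the classification of non-linear equations. Complete lists of integrable
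systems, Russian Math. Surveys 42, No. 4 (1987) 1--63.

\bibitem[Ra]{Ra} M. S. Raghunathan, Discrete Subgroups of Lie Groups, Springer,
1972.

\bibitem[Ro]{Ro} L. Rowen, Polynomial Identities in Ring Theory, Academic Press,
1980.

\bibitem[SW]{SW} J. Sanders and J. P. Wang, On the integrability of homogeneous
scalar evolution equations, J. Differential Equations 147 (1998) 410--434.

\bibitem[Shi]{Shi} Z. Shi, Symmetry lifting and the Boussinesq hierarchy for
fourth-order two-component evolution systems, arXiv:2612.33150.

\bibitem[ZS]{ZS} V. Zakharov and E. Schulman, Integrability of nonlinear systems
and perturbation theory, in What is Integrability?, Springer, 1991, 185--250.

\end{thebibliography}
\end{document}
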